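\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sJ}{\mathsf{J}}
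\newcommand{\sM}{\mathsf{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cc}{C^\infty_{\rm c}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\name}[1]{\textsc{#1}}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Convex Integration with Concentrations and the Cauchy Problem for Ideal Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global admissible weak solutions of the three-dimensional ideal MHD equations on the torus for large, prescribed initial data of finite energy. Our starting point is the convex integration framework of [D.~W.~Boutros, S.~Markfelder and E.~S.~Titi, arXiv:2606.12192]. Its main hypothesis, that the $\Lambda$-convex hull fills the convex hull, fails for MHD. We show that the whole convex hull can nevertheless be reached, with exactly the prescribed total energy at every time, if the oscillations are allowed to concentrate.

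We then give two applications. For the incompressible system, every $L^2$ datum admits a global weak solution whose energy is non-increasing. If the magnetic field has mean zero, the magnetic helicity can be kept arbitrarily close to its initial value. For the isentropic compressible system with $1<\gamma\le 5/3$, every finite-energy datum with density bounded below and non-constant magnetic field admits infinitely many global weak solutions which conserve the energy. This includes smooth data, so weak-strong uniqueness fails for compressible ideal MHD in the finite-energy class. The mechanism is the formation of thin layers of rarefied gas which carry the electric field.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Convex integration and the Cauchy problem}

For inviscid fluids in several space dimensions, the energy bound is too weak to pass to the limit in approximate solutions. Convex integration, which originates in work of \name{Nash}~\cite{Nash} and was adapted to the incompressible Euler equations by \name{De~Lellis}-\name{Sz\'ekelyhidi}~\cite{DS09,DS10}, offers another way to prove existence. \name{Wiedemann}~\cite{Wie} used it to solve these equations for every $L^2$ datum, at the price of an upward jump of the energy at time zero. Solutions without such a jump, called admissible, were obtained for a dense set of data by \name{Sz\'ekelyhidi}-\name{Wiedemann}~\cite{SW}; see \cite{BM} for the compressible Euler equations. Very recently, \name{Demmel}-\name{Wiedemann}~\cite{DW} proved that every $L^2$ datum of the incompressible Euler equations has an admissible weak solution.

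Less is known for ideal magnetohydrodynamics (MHD). In the incompressible case, wild solutions with a symmetry were found in \cite{BLN}, and bounded solutions with compact support by \name{Faraco}-\name{Lindberg}-\name{Sz\'ekelyhidi}~\cite{FLS21}. Unbounded solutions that do not conserve magnetic helicity were constructed by \name{Beekie}-\name{Buckmaster}-\name{Vicol}~\cite{BBV} and, at the critical integrability, in \cite{FLS24}. The relaxation of the system is estimated in \cite{FK}, and \name{Giardi}-\name{Sz\'ekelyhidi}~\cite{GS} reached every H\"older exponent below $1/3$. In the compressible case, \name{Feireisl}-\name{Li}~\cite{FeLi} and \name{Klingenberg}-\name{Markfelder}~\cite{KM} applied convex integration to planar flows with a transversal magnetic field. As far as we know, global existence of admissible weak solutions for general data has remained open for both systems, even for smooth data.

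\name{Boutros}-\name{Markfelder}-\name{Titi}~\cite{BMT}, extending \cite{DS10,Mar}, gave an abstract form of the method which is suited to the Cauchy problem. They write the equations as a linear system with a pointwise constraint, and they measure the distance to the constraint by a \emph{concave} function. The spatial integral of this function is then reduced \emph{at every time} by perturbations which are weakly small uniformly in time. Therefore the solutions inherit both the initial data and the energy of the subsolution. We follow this scheme.

However, the theorem of \cite{BMT} requires that the $\Lambda$-convex hull and the convex hull of the constraint have the same interior. This is false for MHD. The product $E\cdot B$ of the electric and the magnetic field vanishes by Ohm's law and is affine along the wave cone, so the $\Lambda$-convex hull has empty interior \cite{FLS21}. By \cite{BBV,FLS24}, unbounded solutions can circumvent this obstruction. For the Cauchy problem this has to be done without any loss in the energy, whereas the lifting theorem \cite[Thm.~2]{FLS24} requires an energy that exceeds that of the given fields by a fixed factor. The present paper has two new ingredients.
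\begin{itemize}
\item We first concentrate the second moments of a subsolution on thin, rapidly moving slabs, and then place a stationary wave inside these slabs. In this way every point in the interior of the convex hull can be used, and the total energy is preserved exactly (Thm.~\ref{thm:ci}).
\item In the compressible case, an \emph{arbitrary} violation of Ohm's law by a subsolution can be removed, again at constant energy, by inserting thin layers of low density (Prop.~\ref{prop:ohm}).
\end{itemize}

\subsection{The equations and the main results}

On $\T^3=\R^3/\Z^3$ we consider
\begin{align}
\partial_t\rho+\Div(\rho u)&=0,\label{eq:mass}\\
\partial_t(\rho u)+\Div\big(\rho u\otimes u+\sM(B)\big)+\nabla p&=0,\label{eq:mom}\\
\partial_tB+\Curl(B\times u)=0,\qquad \Div B&=0,\label{eq:ind}
\end{align}
where $\sM(B):=\frac12|B|^2\id_3-B\otimes B$. We distinguish two cases.
\begin{itemize}
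\item[(i)] \emph{Incompressible:} $\rho\equiv1$, the pressure $p$ is an unknown, and we put $P:=0$.
\item[(ii)] \emph{Compressible:} $p=\rho^\gamma$ with $\gamma>1$, and we put $P(\rho):=\rho^\gamma/(\gamma-1)$.
\end{itemize}
The total energy is
$$
\cE:=\int_{\T^3}\Big(\tfrac12\rho|u|^2+\tfrac12|B|^2+P(\rho)\Big)\dx .
$$
A \emph{finite-energy state} is a measurable triple $(\rho,u,B)$ on $\T^3$ with $\rho\ge0$, $\Div B=0$ and $\cE<\infty$. In case (i) we also require $\rho\equiv1$ and $\Div u=0$.

\begin{defn}\label{defn:sol}
Let $(\rho_0,u_0,B_0)$ be a finite-energy state with energy $\cE_0$.
\begin{enumerate}
\item A \emph{weak solution} with this datum is a measurable family $(\rho,u,B)(t)$, $t\ge0$, of finite-energy states with locally bounded energy and the following properties.
\begin{itemize}
\item $(\rho,\rho u,B)$ is continuous in time with values in distributions, and equals $(\rho_0,\rho_0u_0,B_0)$ at $t=0$.
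\item $B\times u\in L^1((0,T)\times\T^3)$ for all $T<\infty$.
\item \eqref{eq:mass}-\eqref{eq:ind} hold in the sense of distributions on $(0,\infty)\times\T^3$. In case (i), \eqref{eq:mom} is tested with divergence-free fields.
\end{itemize}
\item A weak solution is \emph{admissible} if $\cE(t)\le\cE_0$ for all $t\ge0$.
\end{enumerate}
\end{defn}

All fluxes are integrable up to $t=0$, so a weak solution also satisfies the usual weak formulation which contains the initial data. Table~\ref{tab} gives an overview of the results.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}\hline
\textsl{Case}&\textsl{Finite-energy data}&\textsl{Admissible solutions}&\\ \hline\hline
(i)&all&exist, with $\cE$ non-increasing&Thm.~\ref{thm:inc}\\ \hline
(i)&all&unique up to $T^*$, then infinitely many&Thm.~\ref{thm:structure}\\ \hline\hline
(ii)&$\inf\rho_0>0$, $B_0$ not constant&infinitely many, with $\cE$ constant&Thm.~\ref{thm:comp}\\ \hline
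(ii)&Lorentz force in a vacuum&none&Prop.~\ref{prop:nonex}\\ \hline
\end{tabular}
\caption{Main results. Thm.~\ref{thm:comp} assumes $\gamma\le5/3$.}\label{tab}
\end{table}

\subsubsection{Incompressible ideal MHD}

If $B$ has mean zero, its magnetic helicity is $\cH(B):=\int A\cdot B\dx$, where $A:=-\Curl\Delta^{-1}B$.

\begin{thm}\label{thm:inc}
Let $u_0,B_0\in L^2(\T^3;\R^3)$ be divergence-free. Then in case (i) there is a weak solution with this datum such that
$$
\cE(t)\le\cE(s)\qquad\text{for all }0\le s\le t<\infty .
$$
If $B_0$ has mean zero and $\ep>0$, the solution can be chosen such that in addition $|\cH(B(t))-\cH(B_0)|\le\ep$ for all $t\ge0$.
\end{thm}

The second statement is motivated by Taylor's conjecture, proved in \cite{FL}, that helicity is conserved in the limit of vanishing viscosity and resistivity. We deduce Thm.~\ref{thm:inc} from the following description of the set of admissible solutions.

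\begin{thm}\label{thm:structure}
For every datum as in Thm.~\ref{thm:inc} there is $T^*\in[0,\infty]$ with the following properties.
\begin{enumerate}
\item All admissible weak solutions coincide at all times $t\le T^*$.
\item There is an admissible weak solution with $\cE(t)=\cE_0$ for all $t\ne T^*$. At each time $t>T^*$ such solutions take infinitely many different values.
\item Every dissipative solution with this datum (see Defn.~\ref{defn:diss}) is a limit of solutions as in (b), in $H^{-2}(\T^3)$ and uniformly in $t\ge0$.
\end{enumerate}
\end{thm}

\begin{rem}
The subsolution behind Thm.~\ref{thm:structure} is obtained by the idea of \cite{DW}: one restarts a dissipative solution at a time where it has lost energy, forms a convex combination, and mollifies at a time-dependent scale. The link between non-uniqueness and such a loss is also pointed out in \cite{DW}. Convex combinations destroy the identity $E\cdot B=0$, and this is why Thm.~\ref{thm:ci} is needed for MHD.
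\end{rem}

\subsubsection{Compressible ideal MHD}

The compressible system behaves quite differently.

\begin{thm}\label{thm:comp}
Let $1<\gamma\le5/3$. Let $(\rho_0,u_0,B_0)$ be a finite-energy state such that $\operatorname{ess\,inf}\rho_0>0$ and $B_0$ is not constant. Then in case (ii) there are weak solutions with this datum such that
\begin{enumerate}
\item $\cE(t)=\cE_0$ for all $t\ge0$,
\item $(\rho,\sqrt\rho\,u,B)\in C([0,\infty);L^\gamma\times L^2\times L^2)$,
\item $\rho$ is continuous and strictly positive on $(0,\infty)\times\T^3$.
\end{enumerate}
At each time $t>0$ these solutions take infinitely many different values.
\end{thm}

The range of $\gamma$ contains the monatomic exponent $5/3$. Smooth data with positive density have a classical solution for a short time, as the system is symmetrizable hyperbolic \cite{Maj}. Hence we obtain:

\begin{cor}\label{cor:wsu}
Let $1<\gamma\le5/3$. In case (ii), weak-strong uniqueness in the class of admissible weak solutions fails on every time interval $[0,T]$, for every smooth datum with $\rho_0>0$ and $\Curl B_0\not\equiv0$.
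\end{cor}

This does not contradict the relative entropy method \cite{Daf}, which applies to solutions with values in a compact subset of $\{\rho>0\}$. Near vacuum the flux $B\times u$ is not controlled by the energy, and our densities have no positive lower bound that is uniform as $t\to0$. The next statement shows that some assumption on $\rho_0$ is needed in Thm.~\ref{thm:comp}.

\begin{prop}\label{prop:nonex}
Let $\gamma>1$ and let $(\rho_0,u_0,B_0)$ be a finite-energy state. Suppose that $\rho_0=0$ on an open set $O$ on which the distribution $\Div\sM(B_0)$ does not vanish identically. Then in case (ii) there is no admissible weak solution with this datum.
\end{prop}

\begin{rem}
Thm.~\ref{thm:comp} is false for constant states, since these are the unique minimizers of $\cE$ for given means of $\rho$, $\rho u$ and $B$. We do not settle existence for general data with constant $B_0$, or for $\gamma>5/3$. Admissibility always refers to the total energy. We make no claim about a local energy inequality, whose flux need not be integrable in the energy class.
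\end{rem}

\subsection{Organization of this paper}

Sect.~\ref{sec:ci} contains the convex integration theorem, which covers both cases. The subsolutions to which it is applied are constructed in Sect.~\ref{sec:inc} for the incompressible system and in Sect.~\ref{sec:comp} for the compressible one. These two sections are independent of each other. Appendix~\ref{app} deals with the attainment of initial data and proves Prop.~\ref{prop:nonex}.

\section{Convex integration with concentrations}\label{sec:ci}

\subsection{Preliminaries}

We write $\av f$ for the spatial mean and $\mathbb P$ for the Leray projection. The operator $\Delta^{-1}$ annihilates constants. Inequalities between symmetric matrices refer to quadratic forms, and $|\cdot|$ is the Euclidean (Frobenius) norm. For a vector field $f$ we set
$$
\cR f:=\nabla v+\nabla v^\top-(\Div v)\id_3,\qquad v:=\Delta^{-1}f .
$$
Then $\cR f$ is symmetric and $\Div\cR f=f-\av f$.

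Let $J$ be a bounded interval. We call a sequence of continuous functions on $\ov J\times\T^3$ \emph{weakly null} if it is uniformly bounded and tends to zero in $C(\ov J;H^{-2})$. The basic example is $a\,e^{i(\lambda\varphi+s_\lambda(t))}$ as $\lambda\to\infty$, where $a,\varphi$ are smooth, $\nabla_x\varphi\ne0$ on the support of $a$, and $s_\lambda$ is real. This follows by integration by parts in $x$. By Fourier expansion, the exponential may be replaced by any smooth periodic profile with mean zero.

\begin{lemma}\label{lemma:null}
If $(f_n)$ is weakly null, then $\cR f_n$, $\nabla\Delta^{-1}f_n$ and $\Delta^{-1}f_n$ tend to zero uniformly.
\end{lemma}

\begin{proof}
For any sequence of times $t_n$ we have $f_n(t_n)\rightharpoonup0$ in $L^4$. The three operators map $L^4$ boundedly into $W^{1,4}$, which embeds compactly into $C(\T^3)$.
\end{proof}

The linear system underlying \eqref{eq:mass}-\eqref{eq:ind} is
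\begin{align}
\partial_t\rho+\Div m&=0,&\partial_tm+\Div\Sigma&=0,\label{eq:lin-fluid}\\
\partial_tB+\Curl E&=0,&\Div B&=0,\label{eq:lin-far}
\end{align}
with $\Sigma$ symmetric. In case (i) we always take $\rho\equiv1$, replace $\Div\Sigma$ by $\mathbb P\Div\Sigma$, and put $p(\rho):=0$. In case (ii) we put $p(\rho):=\rho^\gamma$. In that case any symmetric matrix field $\Psi$ gives a solution
\begin{equation}\label{eq:pot}
(\rho,m,\Sigma)=\big(\Div\Div\Psi,\,-\partial_t\Div\Psi,\,\partial_t^2\Psi\big)
\end{equation}
of \eqref{eq:lin-fluid}, which may be added to any other solution.

\subsection{Geometric setup}

We use the variable
$$
z:=(m/\sqrt\rho,\,B)=(\sqrt\rho\,u,\,B)\in\R^6
$$
and treat the whole matrix $z\otimes z$ as a new unknown $Z\in\Sym(6)$. There are unique linear maps $\sS:\Sym(6)\to\Sym(3)$ and $\sX:\Sym(6)\to\R^3$ with
$$
\sS(\xi\otimes\xi)=a\otimes a+\sM(b),\qquad\sX(\xi\otimes\xi)=b\times a\qquad\text{for }\xi=(a,b)\in\R^3\times\R^3 .
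$$
The map $\sS$ depends only on the two diagonal $3\times3$ blocks, and $\sX$ only on the off-diagonal ones. Moreover $\sS(\id_6)=\frac32\id_3$ and $\sX(\id_6)=0$. For $\rho>0$, the MHD system consists of \eqref{eq:lin-fluid}, \eqref{eq:lin-far} with the fluxes
\begin{equation}\label{eq:flux}
\Sigma=\sS(Z)+p(\rho)\id_3,\qquad E=\rho^{-1/2}\sX(Z),
\end{equation}
together with the constraint $Z=z\otimes z$. In contrast to \cite{BMT}, the constraint set is unbounded. The interior of its convex hull is $\{Z>z\otimes z\}$, and our concave distance function is $\tr Z-|z|^2$.

Put $\sJ_1(R):=\diag(R,0)$ for $R\in\Sym(3)$. For $F\in\R^3$ let $\sJ_2(F)\in\Sym(6)$ be the matrix of the quadratic form $(a,b)\mapsto F\cdot(b\times a)$. Then
\begin{equation}\label{eq:J}
\sS\sJ_1={\rm id},\quad\sX\sJ_2={\rm id},\quad\sS\sJ_2=0,\quad\sX\sJ_1=0,\quad\tr\sJ_2=0,\quad\sJ_2(F)\ge-\tfrac12|F|\,\id_6 .
\end{equation}

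\subsection{Functional setup}

\subsubsection{Convex integration theorem}

Let $I\subset\R$ be an open interval, possibly unbounded.

\begin{defn}\label{defn:sub}
A \emph{subsolution} on $I$ is a tuple $\zeta=(\rho,m,B,Z)$ of smooth functions on $I\times\T^3$ such that $\rho>0$, equations \eqref{eq:lin-fluid}, \eqref{eq:lin-far} hold with the fluxes \eqref{eq:flux}, and
$$
C:=Z-z\otimes z>0\qquad\text{everywhere.}
$$
Its \emph{energy} and its \emph{defect} are the functions of time
$$
\cE_\zeta:=\int_{\T^3}\big(\tfrac12\tr Z+P(\rho)\big)\dx,\qquad D_\zeta:=\int_{\T^3}\tr C\dx .
$$
\end{defn}

We compare two tuples at time $t$ by means of
$$
d_t(\zeta,\zeta'):=\|\rho(t)-\rho'(t)\|_{L^\infty}+\|z(t)-z'(t)\|_{H^{-2}}+\|Z(t)-Z'(t)\|_{H^{-2}} .
$$

\begin{thm}\label{thm:ci}
Consider case (i) or case (ii). Let $\ov\zeta$ be a subsolution on $I$, and let $\ep:I\to(0,\infty)$ be continuous. Then there are distributional solutions of \eqref{eq:mass}-\eqref{eq:ind} on $I\times\T^3$ such that
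\begin{enumerate}
\item $\rho$ is continuous and positive, and $z\in C(I;L^2)$,
\item $\cE(t)=\cE_{\ov\zeta}(t)$ for all $t\in I$,
\item $d_t\big((\rho,\rho u,B,z\otimes z),\ov\zeta\big)\le\ep(t)$ for all $t\in I$.
\end{enumerate}
For each $t\in I$, these solutions give infinitely many different values $z(t)$.
\end{thm}

\begin{rem}\label{rem:correct}
Errors in the fluxes will be absorbed as follows. Let $(\rho,m,B,\Sigma,E)$ be a smooth solution of \eqref{eq:lin-fluid}, \eqref{eq:lin-far} with $\rho>0$, and let $\widehat Z(t,x)$ and $e(t)$ be smooth. By \eqref{eq:J}, the fluxes \eqref{eq:flux} that belong to
\begin{equation}\label{eq:correct}
Z:=\widehat Z+\sJ_1\big(\Sigma-\sS(\widehat Z)-p(\rho)\id_3\big)+\sJ_2\big(\sqrt\rho\,E-\sX(\widehat Z)\big)+e(t)\id_6
\end{equation}
are $\Sigma+\frac32e\,\id_3$ and $E$. Hence the linear equations still hold. The last term in \eqref{eq:correct} adds $3e(t)$ to the energy.
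\end{rem}

\subsubsection{Perturbation property and proof of Thm.~\ref{thm:ci}}

\begin{prop}[Perturbation property]\label{prop:pert}
Let $\zeta$ be a subsolution on $I$, and let $\ep:I\to(0,\infty)$ be continuous. There is a subsolution $\zeta'$ on $I$ such that, for all $t\in I$,
$$
\cE_{\zeta'}(t)=\cE_\zeta(t),\qquad d_t(\zeta',\zeta)\le\ep(t),\qquad D_{\zeta'}(t)\le\tfrac78D_\zeta(t).
$$
\end{prop}

\begin{proof}[Proof of Thm.~\ref{thm:ci}]
We may assume that $\ep(t)\le\frac12\min_x\ov\rho(t,x)$. Let $\zeta_0:=\ov\zeta$, and obtain $\zeta_{q+1}$ from $\zeta_q$ by Prop.~\ref{prop:pert} with the tolerance $2^{-q-1}\ep(t)/(1+\|z_q(t)\|_{H^2})$. Then $\rho_q$ converges locally uniformly to a function $\rho\ge\frac12\ov\rho$.

Since $\|z_q\|_{L^2}^2=\int\tr Z_q\dx-D_{\zeta_q}$, we have at every time
\begin{align*}
\|z_{q+1}-z_q\|_{L^2}^2&=\|z_{q+1}\|_{L^2}^2-\|z_q\|_{L^2}^2-2\int(z_{q+1}-z_q)\cdot z_q\dx\\
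&\le D_{\zeta_q}+\int\tr(Z_{q+1}-Z_q)\dx+2^{-q}\ep\ \le\ (\tfrac78)^qD_{\ov\zeta}+3\cdot2^{-q}\ep .
\end{align*}
So $z_q\to z$ in $L^2$, locally uniformly in time. As $C_q>0$ and $D_{\zeta_q}\to0$, we also have $Z_q\to z\otimes z$ in $L^1$, locally uniformly in time. We can therefore pass to the limit in the equations and in the energy. Summing the tolerances gives (c).

Now apply this with $\ep/n$ in place of $\ep$. For fixed $t$, the resulting values $z^{(n)}(t)$ converge weakly to $\ov z(t)$, while $\|z^{(n)}(t)\|_{L^2}^2\to\int\tr\ov Z(t)\dx>\|\ov z(t)\|_{L^2}^2$. So they form an infinite set.
\end{proof}

\subsection{Proof of the perturbation property (Prop.~\ref{prop:pert})}

\subsubsection{Step 1: perturbation in a single direction}

\begin{lemma}\label{lemma:step}
Let $\zeta$ be a subsolution on $I$, $J\Subset I$ an open interval, $\xi=(a,b)\in\R^6$ and $\delta>0$. Let $\alpha\in\Cc(J\times O)$, where $O\subset\T^3$ is a ball of radius $\frac14$. Assume that $C-\alpha^2\xi\otimes\xi>\delta\id_6$ on $\ov J\times\T^3$. Then there is a subsolution $\zeta'$ with the same energy, equal to $\zeta$ for $t\notin J$, such that for $t\in J$
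\begin{enumerate}
\item $C'\ge C-\alpha^2\xi\otimes\xi-\delta\id_6$,
\item $d_t(\zeta',\zeta)\le\delta$,
\item $D_{\zeta'}(t)\le D_\zeta(t)-\frac12|\xi|^2\int\alpha^2\dx+\delta$.
\end{enumerate}
\end{lemma}

The proof uses a profile which is large in $L^2$ and small in $L^1$, an idea from intermittent convex integration \cite{BV,BBV,CL}. The spatial part of its phase takes over the role of the shifted grids in \cite{DS10,BMT}: it makes the estimates hold at every time.

\begin{proof}
Choose $\chi\in\Cc(J)$ with $\chi(t)\ge2|\alpha||\xi||z|$ everywhere. Then choose a smooth $1$-periodic function $g\ge0$ with $\int_0^1g^2=1$, whose mean $\bar g$ satisfies $\bar g\max\chi\le\delta/2$. The function
$$
G(t,x,\theta):=\alpha^2\big(g(\theta)^2-1\big)\,\xi\otimes\xi+\chi\,\big(g(\theta)-\bar g\big)\,\id_6
$$
has mean zero in $\theta$. Let $G_1$ and $G_2$ be its first and second primitives in $\theta$ with mean zero. From now on $g,G,G_1,G_2$ are evaluated at $\theta=\mu x_1+\mu^2t$, where $\mu\in\N$ is large.

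\emph{Concentration.} Put $\Psi:=\mu^{-4}\sS(G_2)$ and $A:=\mu^{-2}\rho^{-1/2}\sX(G_1)$. Uniformly in $(t,x)$,
\begin{gather*}
|\Div\Div\Psi|+|\partial_t\Div\Psi|+|\Curl A|=O(\mu^{-1}),\\
\partial_t^2\Psi=\sS(G)+O(\mu^{-2}),\qquad\partial_tA=\rho^{-1/2}\sX(G)+O(\mu^{-2}).
\end{gather*}
The field $\partial_t\Div\Psi$ is bounded in $C^1_x$, hence $O(\mu^{-1/2})$ in $C^{1/2}_x$. By the Schauder estimates, $\mathbb P\partial_t\Div\Psi=O(\mu^{-1/2})$ uniformly.

\emph{Oscillation.} As the dimension is three, there is a unit vector $n$ orthogonal to both $a$ and $b$. Using coordinates on $O$, put
$$
W^a:=\lambda^{-1}\sqrt\rho\,\alpha g\cos(\lambda n\cdot x)\,n\times a,\qquad W^b:=\lambda^{-1}\alpha g\cos(\lambda n\cdot x)\,n\times b,
$$
and $w:=\alpha g\sin(\lambda n\cdot x)\,\xi$. For fixed $\mu$ and $\lambda\to\infty$,
$$
(\rho^{-1/2}\Curl W^a,\Curl W^b)=w+O(\lambda^{-1}),\qquad\partial_tW^b=O(\lambda^{-1}).
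$$
Moreover $\partial_t\Curl W^a$ is weakly null, so $\cR\partial_t\Curl W^a\to0$ uniformly by Lemma~\ref{lemma:null}.

\emph{The new subsolution.} Let $\Sigma,E$ be the fluxes of $\zeta$. In case (ii) define
\begin{gather*}
\rho':=\rho+\Div\Div\Psi,\qquad m':=m-\partial_t\Div\Psi+\Curl W^a,\qquad B':=B+\Curl(W^b-A),\\
\Sigma':=\Sigma+\partial_t^2\Psi-\cR\partial_t\Curl W^a,\qquad E':=E+\partial_t(A-W^b).
\end{gather*}
In case (i) keep $\rho'=1$ and replace $\partial_t\Div\Psi$ by $\mathbb P\partial_t\Div\Psi$. In both cases \eqref{eq:lin-fluid} and \eqref{eq:lin-far} hold.

Let $\mu\to\infty$, with $\lambda=\lambda(\mu)$ growing sufficiently fast. Then $G$, $w$ and $|w|^2-\frac12\alpha^2|\xi|^2$ are weakly null, and uniformly
$$
\rho'=\rho+o(1),\quad z'=z+w+o(1),\quad\Sigma'=\Sigma+\sS(G)+o(1),\quad E'=E+\rho^{-1/2}\sX(G)+o(1).
$$
Define $Z'$ by \eqref{eq:correct} with $\widehat Z:=Z+G$, choosing $e(t)$ such that the energy equals $\cE_\zeta$. Since $G$ is weakly null, $e=o(1)$. Thus $Z'=Z+G+o(1)$, and nothing has changed outside a compact subset of $J$. Now (b) and (c) hold for large $\mu$. Finally,
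\begin{align*}
C'={}&C-\alpha^2\xi\otimes\xi-\chi\bar g\,\id_6+o(1)\\
&+\big[\alpha^2g^2\cos^2(\lambda n\cdot x)\,\xi\otimes\xi\big]+\big[\chi g\,\id_6-z\otimes w-w\otimes z\big].
\end{align*}
Both brackets are positive semidefinite, the second because $2|z||w|\le\chi g$. This proves (a) for large $\mu$, and in particular $C'>0$.
\end{proof}

\subsubsection{Step 2: conclusion}

\begin{proof}[Proof of Prop.~\ref{prop:pert}]
Every point $y_0\in I\times\T^3$ has a neighbourhood on which $\frac12C\le\frac58C(y_0)\le\frac34C$. Write each matrix $\frac58C(y_0)$ as a sum of six matrices $\xi\otimes\xi$. Then use a locally finite partition of unity $\sum\phi_i^2=1$ with sufficiently small supports. This gives
$$
\tfrac12C\le\sum_{k\ge1}\alpha_k^2\,\xi_k\otimes\xi_k\le\tfrac34C,
$$
where $\xi_k\in\R^6$, $\alpha_k\in\Cc(J_k\times O_k)$, the $O_k$ are balls of radius $\frac14$, and the intervals $J_k\Subset I$ form a locally finite family.

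Let $\eta(t)$ be the minimum of $\ep(t)$ and $\frac18\min_x\lambda_{\min}(C(t,x))$, and put $\delta_k:=2^{-k}\min_{\ov{J_k}}\eta$. We apply Lemma~\ref{lemma:step} successively with $(J_k,\xi_k,\alpha_k,\delta_k)$, $k=1,2,\dots$ This is possible because, by (a), the matrix $C_{k-1}$ obtained after $k-1$ steps satisfies
$$
C_{k-1}-\alpha_k^2\,\xi_k\otimes\xi_k-\delta_k\id_6\ge\tfrac14C-\eta\,\id_6>0\qquad\text{on }\ov{J_k}\times\T^3 .
$$
On each compact time interval the sequence is eventually constant, so its limit $\zeta'$ is a subsolution with the same energy. By (b), $d_t(\zeta',\zeta)\le\eta(t)\le\ep(t)$. By (c), $D_{\zeta'}\le D_\zeta-\frac14D_\zeta+\eta\le\frac78D_\zeta$.
\end{proof}

\section{Incompressible ideal MHD}\label{sec:inc}

\subsection{Preliminaries and reformulation of the problem}

In case (i) we have $z=(u,B)$ and $\cE(z)=\frac12\|z\|_{L^2}^2$. Let $H$ be the space of pairs of divergence-free $L^2$ fields, and let $z_0:=(u_0,B_0)\in H$. With
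$$
\cL Z:=\big(\mathbb P\Div\sS(Z),\,\Curl\sX(Z)\big)
$$
the system reads $\partial_tz+\cL(z\otimes z)=0$. Note that $\cL(y\,\id_6)=0$ for every scalar function $y(t,x)$. Note also that $\cH$ is uniformly continuous with respect to the $H^{-2}$ norm on bounded subsets of $L^2$, by interpolation.

\begin{defn}\label{defn:diss}
A function $z\in C_{\rm weak}([0,\infty);H)$ with $z(0)=z_0$ is a \emph{dissipative solution} if there is a weakly-$*$ measurable family $Z(t)$ of $\Sym(6)$-valued measures on $\T^3$ such that $\partial_tz+\cL Z=0$ in the sense of distributions and, for a.e.~$t$,
$$
Z(t)\ge z(t)\otimes z(t),\qquad\tfrac12\textstyle\int\tr Z(t)\le\cE_0 .
$$
\end{defn}

Every admissible weak solution is dissipative. By weak lower semicontinuity, a dissipative solution satisfies $\cE(z(t))\le\cE_0$ for all $t$. By Jensen's inequality, countable convex combinations of dissipative solutions are dissipative solutions. We define
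$$
T^*:=\inf\big\{t\ge0\,\big|\,\cE(z(t))<\cE_0\text{ for some dissipative solution }z\big\}\in[0,\infty].
$$

\begin{lemma}\label{lemma:diss}
\begin{enumerate}
\item A dissipative solution exists. If $\av{B_0}=0$, there is one with $\cH(B(t))=\cH(B_0)$ for all $t$.
\item All dissipative solutions coincide at all times $t\le T^*$. On $[0,T^*)$ they solve $\partial_tz+\cL(z\otimes z)=0$ and have energy $\cE_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P_N$ be the projection onto the Fourier modes $|k|\le N$, and solve
$$
\partial_tz^N+P_N\cL(z^N\otimes z^N)=0,\qquad z^N(0)=P_Nz_0 .
$$
This system conserves $\cE$. If $\av{B_0}=0$, it also conserves $\cH$, because $\frac{\rm d}{{\rm d}t}\cH(B^N)=-2\int B^N\cdot(B^N\times u^N)\dx=0$. The $z^N$ are bounded in $L^2$ and uniformly Lipschitz in $H^{-3}$. So a subsequence converges in $H^{-1}$, locally uniformly in time, to some $z\in C_{\rm weak}([0,\infty);H)$, and $z^N\otimes z^N$ converges weakly-$*$ to some $Z$. The inequality $Z\ge z\otimes z$ follows by convexity, and the other properties pass to the limit.

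(b) For $t<T^*$ we have $\cE(z(t))=\cE_0$, which forces $Z=z\otimes z$ for a.e.~$t<T^*$. The average of two dissipative solutions also has energy $\cE_0$ for $t<T^*$. By strict convexity of $\cE$ the two agree there. By weak continuity they agree at $T^*$ if $T^*<\infty$.
\end{proof}

\subsection{Construction of a subsolution}

The next statement is a variant of \cite[Lemma~3]{DW}.

\begin{prop}\label{prop:inc-sub}
Let $T^*<\infty$, let $z^*$ be a dissipative solution and let $\ep>0$. There is a subsolution $\ov\zeta$ on $I:=(T^*,\infty)$ with energy $\cE_0$ such that $\sup_I\|\ov z-z^*\|_{H^{-1}}\le\ep$, and $\ov z(t)\to z^*(T^*)$ in $H^{-1}$ as $t\searrow T^*$.
\end{prop}

\begin{proof}
Choose times $s_n\ge T^*$ with $s_n\to T^*$, and dissipative solutions $z^n$ with $\kappa_n:=\cE_0-\cE(z^n(s_n))>0$. On $[s_n,\infty)$ replace $z^n$ by a dissipative solution with datum $z^n(s_n)$. The result is still a dissipative solution with datum $z_0$, and now $\frac12\int\tr Z^n\le\cE_0-\kappa_n$ for a.e.~$t>s_n$. For small $\theta>0$, the pair
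$$
(z,Z):=(1-\theta)(z^*,Z^*)+\theta\sum_{n\ge1}2^{-n}(z^n,Z^n)
$$
is a dissipative solution with $\sup_t\|z-z^*\|_{L^2}\le\ep/2$ and
$$
\tfrac12{\textstyle\int}\tr Z(t)\le\cE_0-\sigma(t),\qquad\sigma(t):=\theta\sum_{s_n<t}2^{-n}\kappa_n .
$$
The function $\sigma$ is positive and non-decreasing on $I$. Fix a smooth function $\eta>0$ on $I$ with $\eta(t)\le\frac1{10}\sigma\big(\frac12(t+T^*)\big)$.

Let $(\chi_j)$ be a locally finite partition of unity on $I$ with $\chi_j\in\Cc(I)$. Let $(z_j,Z_j)$ be a space-time mollification of $(z,Z)$ at a scale $\ell_j<\frac12\operatorname{dist}(\operatorname{supp}\chi_j,T^*)$. Put $\ov z:=\sum\chi_jz_j$ and $\widetilde Z:=\sum\chi_jZ_j$. These fields are smooth, $\widetilde Z\ge\ov z\otimes\ov z$ by Jensen's inequality, and $\frac12\int\tr\widetilde Z\dx\le\cE_0-10\eta$. Moreover
$$
\partial_t\ov z+\cL\widetilde Z=\sum_j\dot\chi_jz_j=\sum_j\dot\chi_j(z_j-z)=:(r^u,r^B).
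$$
The fields $r^u,r^B$ are smooth and divergence-free. They have mean zero, since $\av z$ is constant in time. So
$$
Y:=-\sJ_1(\cR r^u)+\sJ_2(\Curl\Delta^{-1}r^B)
$$
satisfies $\cL Y=-(r^u,r^B)$, and $\|Y\|_{L^2}$ is bounded by a constant times $\|(r^u,r^B)\|_{H^{-1}}$. As $z\in C([0,\infty);H^{-1})$, we can choose the $\ell_j$ so small that
$$
\|Y(t)\|_{L^2}\le\eta(t),\qquad\|\ov z(t)-z(t)\|_{H^{-1}}\le\min\{\ep/2,\,t-T^*\}\qquad\text{for all }t\in I .
$$
Now set
$$
\ov Z:=\widetilde Z+Y+\big(|Y|^2+\eta^2\big)^{1/2}\id_6+e(t)\id_6 .
$$
The sum of the second and third terms is positive definite and contributes less than $10\eta$ to the energy. Hence there is a smooth $e>0$ for which the energy equals $\cE_0$, and $(\ov z,\ov Z)$ is a subsolution. Finally, $z(T^*)=z^*(T^*)$ by Lemma~\ref{lemma:diss}~(b).
\end{proof}

\subsection{Proof of Thms.~\ref{thm:inc} and \ref{thm:structure}}

\begin{proof}[Proof of Thm.~\ref{thm:structure}]
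Item (a) follows from Lemma~\ref{lemma:diss}, and so does the whole theorem if $T^*=\infty$. Let $T^*<\infty$, let $z^*$ be a dissipative solution, and let $\ep>0$. Apply Thm.~\ref{thm:ci} to the subsolution of Prop.~\ref{prop:inc-sub}, with the tolerance $\min\{\ep,t-T^*\}$. Extend each of the resulting solutions $z$ by $z^*$ to $[0,T^*]$.

Then $z$ is bounded in $L^2$ and continuous in $H^{-2}$, also at $T^*$. It solves the equations on both sides of $T^*$, so it is a weak solution. Its energy is $\cE_0$ for $t\ne T^*$ and at most $\cE_0$ at $T^*$. Finally, $\sup_t\|z-z^*\|_{H^{-2}}\le2\ep$. This proves (b) and (c).
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:inc}]
We assume $\av{B_0}=0$; otherwise omit every reference to $\cH$. Consider all pairs $(T,z)$, where $T\in[0,\infty]$ and $z$ is a weakly continuous solution on $[0,T]\cap\R$ with datum $z_0$, non-increasing energy and constant helicity. The pair $(0,z_0)$ is an example. We order these pairs by extension.

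Every chain has an upper bound. Indeed, suppose that its union is defined on $[0,T)$ with $T<\infty$. It is bounded in $L^2$ and Lipschitz in $H^{-3}$, so it has a weak limit at $T$. The extension has the required properties, as $\cE$ is weakly lower semicontinuous and $\cH$ is weakly continuous. By Zorn's lemma there is a maximal pair $(T,z)$. If $T=\infty$, we are done.

If $T<\infty$, take $z(T)$ as a new datum, and let $z^*$ be the dissipative solution with constant helicity from Lemma~\ref{lemma:diss}~(a). For this datum $T^*=0$, since otherwise $z^*$ would extend $z$ by Lemma~\ref{lemma:diss}~(b). So Thm.~\ref{thm:structure} gives a global solution with datum $z(T)$ and constant energy, which is arbitrarily close to $z^*$ in $H^{-2}$, uniformly in time. In particular we can keep its helicity within $\ep$ of $\cH(B_0)$. We continue $z$ by this solution.
\end{proof}

\section{Compressible ideal MHD}\label{sec:comp}

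\subsection{Preliminaries and reformulation of the problem}

In this section we consider case (ii). A \emph{subsolution with error} $F\in C^\infty(I\times\T^3;\R^3)$ is defined as in Defn.~\ref{defn:sub}, except that the electric field in \eqref{eq:lin-far} is
$$
E=\rho^{-1/2}\sX(Z)+F .
$$
To control $B\times u$ near the initial time we use the quantity
$$
\cW_\zeta(t):=\int_{\T^3}\rho^{-1/2}\tr Z\dx .
$$
Thm.~\ref{thm:comp} follows from the next two propositions. The first says that Ohm's law can be disregarded on the level of subsolutions. The second uses this freedom to let the magnetic field diffuse. The magnetic energy which is released pays for everything else.

\begin{prop}\label{prop:ohm}
Let $\zeta$ be a subsolution with error $F$ on $I$, and let $\ep:I\to(0,\infty)$ be continuous. There is a subsolution $\zeta'$ on $I$, without error and with the same energy, such that at every time
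\begin{equation}\label{eq:ohm}
\|\rho'-\rho\|_{L^2}+\|z'-z\|_{L^2}\le\ep,\qquad\cW_{\zeta'}\le\cW_\zeta+18\|F\|_{L^1}+\ep .
\end{equation}
\end{prop}

\begin{prop}\label{prop:comp-sub}
Under the assumptions of Thm.~\ref{thm:comp}, there is a subsolution $\zeta$ with some error $F$ on $(0,\infty)$ with the following properties. Its energy is $\cE_0$, the fields $(\rho,m,B)(t)$ tend to $(\rho_0,\rho_0u_0,B_0)$ in the sense of distributions as $t\to0$, and
$$
\int_0^1\big(\cW_\zeta(t)+\|F(t)\|_{L^1}\big)\dt<\infty .
$$
\end{prop}

\subsection{Layers of low density (proof of Prop.~\ref{prop:ohm})}

It suffices to prove a local statement. Let $\zeta$ have the error $F+\widetilde F$, where $F$ has compact support in $J\times\T^3$ for an open interval $J\Subset I$, and let $\ep>0$ be a number. We construct a subsolution $\zeta'$ with error $\widetilde F$ and the same energy, which equals $\zeta$ for $t\notin J$ and satisfies \eqref{eq:ohm}. The proposition then follows by splitting the error with a locally finite partition of unity in time, and removing the pieces one after the other with summable tolerances.

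\subsubsection{Step 1: the layers}

The layers have to move with the gas, so we use transported phases, as in \cite{Ise}. Let $u:=m/\rho$. For $t\in\ov J$ let $\Phi(t,\cdot)$ be the inverse of the flow map of $u$. This is a diffeomorphism of $\T^3$, and $(\partial_t+u\cdot\nabla)\Phi=0$. For $k\in\Z^3\setminus\{0\}$ put
$$
n_k:=\nabla(k\cdot\Phi)/|\nabla(k\cdot\Phi)| .
$$
At each point these vectors are dense in the unit sphere. So near each point three of them are close to the standard basis. Since $\sqrt3<2$, a partition of unity gives a finite decomposition
$$
F=\sum_kf_kn_k,\qquad\sum_k|f_k|\le2|F|,\qquad f_k\in\Cc(J\times\T^3).
$$
Choose $\tilde f_k\in\Cc(J\times\T^3)$ with $\tilde f_k\ge|f_k|$ and $\sum\tilde f_k\le2|F|+\ep/18$. Choose $\chi\in\Cc(J;[0,1])$ equal to $1$ on the supports of the $\tilde f_k$.

We use two parameters. First $r>0$ is chosen small, and then $\lambda\in\N$ is chosen large. Constants in $O(\cdot)$ depend on neither of them, and $o(1)$ means uniform convergence to zero as $\lambda\to\infty$ for fixed $r$.

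Let $g\ge0$ be smooth and $1$-periodic, with mean one and support in $[-r,r]+\Z$. Let $\omega\in C^\infty(\T^3;[0,1])$ have support of measure $O(r)$, and be equal to $1$ at every $y$ where one of the finitely many $g(k\cdot y)$ is non-zero. Put
$$
g_k:=g(\lambda k\cdot\Phi),\qquad\omega_\lambda:=\omega(\lambda\Phi),\qquad\bar\omega:=\av{\rho\,\omega_\lambda}/\av\rho .
$$
The set $\{\omega_\lambda(t,\cdot)\ne0\}$, which we call the \emph{layers}, has measure $O(r)$. The number $\bar\omega=O(r)$ does not depend on time, and it tends to $\av\omega$ as $\lambda\to\infty$. Define
$$
\vartheta:=-(1-r)\,\frac{\omega_\lambda-\bar\omega}{1-\bar\omega},\qquad h:=1+\chi\vartheta .
$$
These functions have the following properties.
\begin{itemize}
\item $(\partial_t+u\cdot\nabla)\vartheta=0$ and $\av{\vartheta\rho}=0$. As $\lambda\to\infty$, $\vartheta$ and $g_k-1$ are weakly null.
\item $r\le h\le1+O(r)$, and $h\ge1$ outside the layers.
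\item $h=r$ wherever $\tilde f_kg_k\ne0$ for some $k$.
\end{itemize}

\subsubsection{Step 2: the linear equations}

Set
$$
\rho':=h\rho,\qquad m':=hm+j,\qquad j:=-\dot\chi\,\nabla\Delta^{-1}(\vartheta\rho)-\chi\av{\vartheta m},\qquad B':=B .
$$
Then $\partial_t\rho'+\Div m'=0$, and $j=o(1)$ by Lemma~\ref{lemma:null}. A direct computation gives
\begin{gather*}
\partial_t(\chi\vartheta m)+\Div(\chi\vartheta\rho\,u\otimes u)=\vartheta\big(\dot\chi m+\chi\rho(\partial_tu+u\cdot\nabla u)\big)=:f,\\
\partial_tj=-\nabla\pi-\av f,\qquad\text{where }\pi:=\ddot\chi\,\Delta^{-1}(\vartheta\rho)-\dot\chi\,\Delta^{-1}\Div(\vartheta m).
\end{gather*}
Here $f$ is weakly null, and $\pi=o(1)$.

Inside the layers we need a large covariance which exerts no normal stress. The matrices $N_k:=\diag(\id_3,\id_3+3n_k\otimes n_k)$ provide it, since
$$
N_k\ge\id_6,\qquad\tr N_k=9,\qquad\sX(N_k)=0,\qquad\sS(N_k)=3(\id_3-n_k\otimes n_k).
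$$
Put $G:=\sqrt{r\rho}\,\sum_k\tilde f_k(g_k-1)N_k$. As $\nabla g_k$ is parallel to $n_k$, we have $\sS(N_k)\nabla g_k=0$. So $\Div\sS(G)$ is weakly null. The momentum equation $\partial_tm'+\Div\Sigma'=0$ holds with
\begin{align}
\Sigma'&:=\Sigma+(h-1)\rho\,u\otimes u+\sS(G)-\cR\big(f+\Div\sS(G)\big)+\pi\id_3\notag\\
&\phantom{:}=\Sigma+(h-1)\rho\,u\otimes u+\sS(G)+o(1).\label{eq:layer-S}
\end{align}
Adding a gradient to $E$ does not affect \eqref{eq:lin-far}. With a periodic primitive $q$ of $g-1$, we set
\begin{equation}\label{eq:layer-E}
E':=E+\nabla\sum_k\frac{f_k\,q(\lambda k\cdot\Phi)}{\lambda|\nabla(k\cdot\Phi)|}=E-F+\sum_kf_kg_kn_k+o(1).
\end{equation}
Thus the error $F$ has been moved into the layers.

\subsubsection{Step 3: conclusion}

Write $C=C^{\rm d}+C^{\rm o}$, where $C^{\rm d}$ consists of the two diagonal blocks. Put $\hat z:=(\sqrt{h\rho}\,u,B)$, so that $z'=\hat z+o(1)$. Let $\widehat Z:=\hat z\otimes\hat z+\widehat C$ with
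$$
\widehat C:=C^{\rm d}+\sqrt h\,C^{\rm o}+(1-h^\gamma)\rho^\gamma\sJ_1(\id_3)+G+\sJ_2\Big(\sqrt{r\rho}\sum_kf_kg_kn_k\Big).
$$
By \eqref{eq:layer-S}, \eqref{eq:layer-E} and the properties of $h$,
$$
\Sigma'=\sS(\widehat Z)+p(\rho')\id_3+o(1),\qquad E'=(\rho')^{-1/2}\sX(\widehat Z)+\widetilde F+o(1).
$$
Moreover $\tr\widehat Z=\Theta+\tr G$, where
$$
\Theta:=h\rho|u|^2+|B|^2+\tr C+3(1-h^\gamma)\rho^\gamma .
$$
The function $\Theta$ is $O(1)$ everywhere and equals $\tr Z+O(r)$ outside the layers. Define $Z'$ by \eqref{eq:correct}, with $E'-\widetilde F$ in place of $E$, and choose $e$ such that the energy is unchanged. Then $e=O(r)+o(1)$ and $Z'=\widehat Z+e\,\id_6+o(1)$. The tuple $\zeta':=(\rho',m',B',Z')$ solves the equations with error $\widetilde F$, and it equals $\zeta$ for $t\notin J$.

Next we check positivity. Let $\kappa>0$ be such that $C\ge\kappa\id_6$ on $\ov J\times\T^3$. Then $C^{\rm d}\ge\kappa\id_6$ as well. Where $h\le1$, the matrix $C^{\rm d}+\sqrt h\,C^{\rm o}$ is a convex combination of $C$ and $C^{\rm d}$, and $1-h^\gamma\ge0$. Elsewhere $h=1+O(r)$. So the first three terms of $\widehat C$ add up to at least $(\kappa-O(r))\id_6$. By \eqref{eq:J} and $\tilde f_k\ge|f_k|$, the last two terms add up to at least
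$$
-\sqrt{r\rho}\sum_k\tilde f_kN_k=O(\sqrt r).
$$
Therefore $C'\ge(\kappa-O(\sqrt r)-o(1))\id_6$.

Finally, $\|\rho'-\rho\|_{L^2}+\|z'-z\|_{L^2}=O(\sqrt r)+o(1)$. The layers contribute $O(r)\cdot r^{-1/2}$ to $\int(h\rho)^{-1/2}\Theta\dx$, and $(h\rho)^{-1/2}\tr G\le9\sum\tilde f_kg_k$. Hence
$$
\cW_{\zeta'}\le\cW_\zeta+9\sum_k\int\tilde f_k\dx+O(\sqrt r)+o(1)\le\cW_\zeta+18\|F\|_{L^1}+\tfrac\ep2+O(\sqrt r)+o(1).
$$
Taking $r$ small and then $\lambda$ large completes the proof of Prop.~\ref{prop:ohm}.\qed

\subsection{A subsolution for given data (proof of Prop.~\ref{prop:comp-sub})}

We start from a dissipative solution of the Euler equations without magnetic field. The following existence result is due to \name{Breit}-\name{Feireisl}-\name{Hofmanov\'a}~\cite{BFH}. In their terminology, $U^{\rm e}$ and $\Pi^{\rm e}$ are the sums of the Young measure averages and the concentration measures, and the two inequalities follow from Jensen's inequality.

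\begin{thm}[See \cite{BFH}]\label{thm:BFH}
Let $\gamma>1$, $\rho_0\ge0$ and $\cE^{\rm e}:=\int(\frac12\rho_0|u_0|^2+P(\rho_0))\dx<\infty$. There exist
$$
(\rho^{\rm e},m^{\rm e})\in C_{\rm weak}\big([0,\infty);L^\gamma\times L^{2\gamma/(\gamma+1)}\big),\qquad\rho^{\rm e}\ge0,\qquad m^{\rm e}=\rho^{\rm e}u^{\rm e},
$$
with initial value $(\rho_0,\rho_0u_0)$, and weakly-$*$ measurable families of measures $U^{\rm e}\ge\rho^{\rm e}u^{\rm e}\otimes u^{\rm e}$ and $\Pi^{\rm e}\ge(\rho^{\rm e})^\gamma$ on $\T^3$, such that \eqref{eq:lin-fluid} holds with $\Sigma=U^{\rm e}+\Pi^{\rm e}\id_3$ and
$$
\int_{\T^3}\Big(\tfrac12\tr U^{\rm e}+\tfrac1{\gamma-1}\Pi^{\rm e}\Big)\le\cE^{\rm e}\qquad\text{for a.e. }t>0 .
$$
\end{thm}

This solution may contain vacuum, where it cannot absorb the Lorentz force. We fill the vacuum by a convolution whose scale is roughly proportional to $t$. Time-dependent kernels are also used to build subsolutions in \cite{Wie,BMT,DW}. Here the kernel has to respect the convex constraints and needs heavy tails, and we obtain it by averaging over Galilean transformations.

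Throughout the proof, $\beta:=\frac1{100}$ and $\bar t:=\min\{t,1\}$. Positive constants $c,K$ depend only on the datum and on $\gamma$. Two small parameters $\ep,\tau\in(0,\frac12)$ will be fixed, first $\ep$ and then $\tau$. Functions on $\T^3$ are identified with periodic functions on $\R^3$.

\subsubsection{Step 1: the magnetic field}

Fix $\chi\in C^\infty([0,\infty);[0,1])$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. By assumption $b:=B_0-\av{B_0}\ne0$. Put
$$
B(t):=\av{B_0}+\chi(t/\tau)\,e^{t^\beta\Delta}b,\qquad E:=\partial_t\Curl\Delta^{-1}B .
$$
These fields are smooth for $t>0$ and solve \eqref{eq:lin-far}. Moreover $B(t)\to B_0$ in $L^2$ as $t\to0$, and
\begin{equation}\label{eq:E}
\|E(t)\|_{L^2}\le K\big(\tau^{-1}+t^{\beta/2-1}\big).
\end{equation}
Since $\|e^{s\Delta}b\|_{L^2}\le e^{-4\pi^2s}\|b\|_{L^2}$, the magnetic energy drops:
\begin{equation}\label{eq:gain}
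\tfrac12\|B(t)\|_{L^2}^2\le\tfrac12\|B_0\|_{L^2}^2-12\kappa(t),\qquad\kappa(t):=\tfrac1{48}\|b\|_{L^2}^2\,\bar t^{\,\beta}.
\end{equation}
The stress $N:=\sM(B)-\sM(\av{B_0})$ vanishes for $t\ge\tau$. The heat kernel estimates give $\|N(t)\|_{C^2}\le Kt^{-3\beta}$, so that $\int_0^t\|N\|_{C^2}\le K\tau^\beta t^{1-4\beta}$. Let $(\rho^\flat,m^\flat,\Sigma^\flat)$ be given by \eqref{eq:pot} with the potential
$$
\Psi^\flat(t):=\chi(t)\int_0^t(t-s)N(s)\,{\rm d}s .
$$
Then
\begin{equation}\label{eq:flat}
|\rho^\flat|\le K\tau^\beta\bar t^{\,2-4\beta},\qquad|m^\flat|\le K\tau^\beta\bar t^{\,1-4\beta},\qquad|\Sigma^\flat-N|\le K\tau^\beta\bar t .
\end{equation}
For the last estimate, note that $\Sigma^\flat-N$ is supported in $\frac12\le t\le1$.

\subsubsection{Step 2: every large ball contains slow gas}

Let $L:=L_0\bar t^{-3/5}$ and $r:=Lt$. We claim that, if the constant $L_0\ge1$ is large, then for every $t>0$ and every ball $Q\subset\R^3$ of radius $r$
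\begin{equation}\label{eq:slow}
\int_Q\rho^{\rm e}(t)\,\mathbf 1_{\{|u^{\rm e}(t)|\le L\}}\dx\ge c\,r^3 .
\end{equation}
At all times we have $\int_Q\rho^{\rm e}|u^{\rm e}|^2\dx\le K(1+r^3)$. Take $\psi\in\Cc(Q;[0,1])$ with $|\nabla\psi|\le4/r$ and $\psi=1$ on the concentric ball of radius $r/2$. Let $y(s):=(\int\rho^{\rm e}(s)\psi^2\dx)^{1/2}$. The continuity equation and the Cauchy-Schwarz inequality give
$$
\big|(y^2)'\big|\le Kr^{-1}(1+r^3)^{1/2}\,y .
$$
As $\rho_0$ is bounded below, $y(0)\ge c\,r^{3/2}$. Hence $y(t)\ge c\,r^{3/2}-KL^{-1}(1+r^3)^{1/2}$. The mass in $Q$ with speed larger than $L$ is at most $KL^{-2}(1+r^3)$. Finally, $L^2r^3\ge L_0^5$ implies $L^{-2}(1+r^3)\le2L_0^{-2}r^3$. This proves \eqref{eq:slow}. From now on $L_0$ is fixed.

\subsubsection{Step 3: averaging over Galilean transformations}

Let $\phi$ be the probability density on $\R^3$ proportional to $(1+|v|^2)^{-3}$. It has mean zero and a finite second moment. Let $v_1,v_2,\dots$ be independent random vectors, where $v_j$ has the density $\ep_j^{-3}\phi(\cdot/\ep_j)$ and $\ep_j:=\ep\,2^{-j\beta}$. Put
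$$
V(t):=\sum_{j:\,2^{-j}<t}v_j,\qquad Y(t):=\int_0^tV(s)\,{\rm d}s .
$$
The series converges absolutely almost surely. We have $\Ex V(t)=0$ and $\Ex|V(t)|^2\le K\ep^2\bar t^{\,2\beta}$. Define
\begin{gather*}
\rho^*:=\Ex\,\rho^{\rm e},\qquad m^*:=\Ex\,(m^{\rm e}+\rho^{\rm e}V),\qquad\Pi^*:=\Ex\,\Pi^{\rm e},\\
U^*:=\Ex\,\big(U^{\rm e}+m^{\rm e}\otimes V+V\otimes m^{\rm e}+\rho^{\rm e}V\otimes V\big),
\end{gather*}
where all fields with superscript e are evaluated at $(t,x-Y(t))$.

\emph{Equations and energy.} By Galilean invariance, the fields under the expectation solve \eqref{eq:lin-fluid} up to the source
$$
\sum_jv_j\,\rho^{\rm e}\big(2^{-j},x-Y(2^{-j})\big)\,\delta_{\{t=2^{-j}\}}
$$
in the momentum equation. Its expectation is zero, because $v_j$ has mean zero and is independent of $Y(2^{-j})$. So $(\rho^*,m^*,U^*+\Pi^*\id_3)$ solves \eqref{eq:lin-fluid}. As $t\to0$, $(\rho^*,m^*)$ tends to $(\rho_0,\rho_0u_0)$ in the sense of distributions. For small $\ep$ we have $\Ex|V|^2\le\frac12$ and
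\begin{equation}\label{eq:star-energy}
\int\Big(\tfrac12\tr U^*+\tfrac1{\gamma-1}\Pi^*\Big)\le\cE^{\rm e}+\tfrac12\av{\rho_0}\,\Ex|V|^2\le\cE^{\rm e}+\kappa .
\end{equation}

\emph{Regularity.} Given $t$, choose $j$ with $\bar t/4<2^{-j}\le\bar t/2$, and put $s:=t-2^{-j}\in[t/2,t]$. Write $V=V'+v_j$ and $Y=Y'+sv_j$, with $(V',Y')$ independent of $v_j$. Taking the expectation in $v_j$ is a convolution with $\phi$, rescaled to the length $\ell:=s\ep_j\ge c\,\ep\bar t^{\,1+\beta}$ and multiplied by a polynomial of degree at most two. These kernels have smooth periodizations. So the starred fields are smooth in $x$, with bounds that are locally uniform in $t>0$. By Jensen's inequality,
\begin{equation}\label{eq:star-upper}
(\rho^*)^\gamma\le\Pi^*\le K(1+\ell^{-3}).
\end{equation}

\emph{Lower bound.} The event $|V'|\le1$ has probability at least $\frac12$. On the ball $|v|\le r/s\le2L$, the density of $v_j$ is at least $c\,\ep_j^3L^{-6}$. Hence \eqref{eq:slow} yields, for every $x$,
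$$
\Ex\big(\rho^{\rm e}\,\mathbf 1_{\{|u^{\rm e}+V|\le4L\}}\big)\ge c\,\ep_j^3L^{-6}s^{-3}r^3\ge c\,\ep_j^3L^{-3}\ge2\delta(t),\qquad\delta(t):=c_0\,\ep^3\,\bar t^{\,9/5+3\beta},
$$
with a suitable constant $c_0>0$. Let $(y_0,y)\in\R\times\R^3$. Since $U^{\rm e}\ge\rho^{\rm e}u^{\rm e}\otimes u^{\rm e}$, we get
\begin{align}
\rho^*y_0^2+2y_0\,m^*\cdot y+y\cdot U^*y&\ge\Ex\Big(\rho^{\rm e}\big(y_0+y\cdot(u^{\rm e}+V)\big)^2\Big)\notag\\
&\ge2\delta\,\big(\tfrac12y_0^2-16L^2|y|^2\big)_+\ \ge\ \delta y_0^2-\tfrac12\kappa|y|^2 .\label{eq:star-lower}
\end{align}
The last inequality holds for small $\ep$, because $\delta L^2\le K\ep^3\bar t^{\,3/5}$. In particular $\rho^*\ge\delta$. From now on $\ep$ is fixed.

\subsubsection{Step 4: adding the Lorentz force}

The fields
$$
\rho:=\rho^*+\rho^\flat,\qquad m:=m^*+m^\flat,\qquad\Sigma:=U^*+\Pi^*\id_3+\Sigma^\flat+\sM(\av{B_0})+4\kappa\,\id_3
$$
solve \eqref{eq:lin-fluid}. We choose $\tau$ so small that, for all $t>0$,
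\begin{equation}\label{eq:small}
|\rho^\flat|\le\tfrac12\delta,\qquad|m^\flat|^2\le\tfrac14\delta\kappa,\qquad|\Sigma^\flat-N|\le\kappa,\qquad\rho^\gamma\le(\rho^*)^\gamma+(\gamma-1)\kappa .
\end{equation}
The first three conditions can be met by \eqref{eq:flat}, since $2-8\beta>\frac95+4\beta$. For the fourth we use \eqref{eq:star-upper} and $3(\gamma-1)/\gamma\le\frac65$. They give
$$
\rho^\gamma-(\rho^*)^\gamma\le\gamma(2\rho^*)^{\gamma-1}|\rho^\flat|\le K\ep^{-6/5}\tau^\beta\,\bar t^{\,2-4\beta-\frac65(1+\beta)},
$$
and the exponent is larger than $\beta$.

Now $\rho\ge\delta/2$. By \eqref{eq:star-lower} and \eqref{eq:small},
$$
\rho y_0^2+2y_0\,m\cdot y+y\cdot(U^*+\kappa\id_3)y\ge\tfrac12\delta y_0^2-2|m^\flat||y_0||y|+\tfrac12\kappa|y|^2\ge0 .
$$
Taking $y_0=-m\cdot y/\rho$ shows that $U^*-m\otimes m/\rho\ge-\kappa\id_3$. Consider the Reynolds stress
\begin{align*}
R&:=\Sigma-\frac{m\otimes m}\rho-\rho^\gamma\id_3-\sM(B)\\
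&\phantom{:}=\Big(U^*-\frac{m\otimes m}\rho\Big)+(\Pi^*-\rho^\gamma)\id_3+(\Sigma^\flat-N)+4\kappa\,\id_3 .
\end{align*}
Each of the first three terms in the last line is at least $-\kappa\id_3$. Furthermore, $\Pi^*-\rho^\gamma+(\gamma-1)\kappa\ge0$, and $\gamma\le\frac53$ means $\frac32\le\frac1{\gamma-1}$. So
$$
P(\rho)+\tfrac32(\Pi^*-\rho^\gamma)\le\tfrac1{\gamma-1}\Pi^*+\kappa .
$$
Let $\cE(t)$ be the energy of the state $(\rho,m/\rho,B)(t)$. By \eqref{eq:gain} and \eqref{eq:star-energy}, the sum $\cE+\frac12\int\tr R\dx$ is at most $\cE_0+(1+1+\frac32+6-12)\kappa$. We have shown that, for a.e.~$t>0$,
\begin{equation}\label{eq:R}
R\ge\kappa\,\id_3,\qquad\cE+\tfrac12\int\tr R\dx\le\cE_0-\kappa .
\end{equation}

\subsubsection{Step 5: smoothing in time and conclusion}

Define $\Psi$ by $\partial_t^2\Psi=\Sigma$, $\partial_t\Psi(1)=-\cR m(1)$ and $\Psi(1)=\Delta^{-1}\rho(1)\,\id_3$. Then $(\rho-\av\rho,m-\av m,\Sigma)$ is given by \eqref{eq:pot}. Both $\Psi$ and $\partial_t\Psi$ are continuous on $(0,\infty)$ with values in every $C^k(\T^3)$.

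Let $(\chi_i)$ be a locally finite partition of unity on $(0,\infty)$ with compact supports. Let a subscript $i$ on a field denote mollification in time at a small scale $\ell_i$. Let $(\tilde\rho-\av\rho,\tilde m-\av m,\widetilde\Sigma)$ be given by \eqref{eq:pot} with the smooth potential $\sum\chi_i\Psi_i$. Then
$$
\widetilde\Sigma=\sum_i\chi_i\Sigma_i+\sum_i\big(2\dot\chi_i\,\partial_t(\Psi_i-\Psi)+\ddot\chi_i(\Psi_i-\Psi)\big).
$$
Let $\widetilde R$ be the Reynolds stress of $(\tilde\rho,\tilde m,B,\widetilde\Sigma)$. The function $\Sigma-R$ is continuous. So, by the choice of the $\ell_i$, the quantities
$$
|\tilde\rho-\rho|,\qquad|\tilde m-m|,\qquad\Big|\widetilde R-\sum_i\chi_iR_i\Big|
$$
can be made smaller than any prescribed positive continuous function of $t$. Since $\kappa$ and $\cE$ are continuous, we can arrange that \eqref{eq:R} holds for the new fields at all times, with $\kappa/2$ in place of $\kappa$. We can also arrange that $\tilde\rho\ge\delta/4$ and $|\tilde\rho-\rho|+|\tilde m-m|\le t$.

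Drop the tildes and put $Z:=z\otimes z+\sJ_1(R)+e(t)\id_6$, where the smooth function $e>0$ is chosen such that the energy is $\cE_0$. Then $\zeta:=(\rho,m,B,Z)$ is a subsolution with error $F=E-B\times u$, and it attains the datum in the sense of distributions. Finally,
$$
\cW_\zeta\le4\cE_0\,\delta^{-1/2},\qquad\|F\|_{L^1}\le\|E\|_{L^2}+\tfrac12\cW_\zeta .
$$
Both are integrable on $(0,1)$, by \eqref{eq:E} and because $\frac95+3\beta<2$. This proves Prop.~\ref{prop:comp-sub}.\qed

\subsection{Proof of Thm.~\ref{thm:comp}}

\begin{proof}
Let $z_0:=(\sqrt{\rho_0}\,u_0,B_0)$. By Lemma~\ref{lemma:strong}, the subsolution of Prop.~\ref{prop:comp-sub} satisfies $(\rho,z)(t)\to(\rho_0,z_0)$ in $L^\gamma\times L^2$ as $t\to0$. Apply Prop.~\ref{prop:ohm} with $\ep(t)=t$. Since $\gamma\le2$, this gives a subsolution $\ov\zeta$ on $(0,\infty)$ with the same limit at $t=0$, with energy $\cE_0$, and with $\cW_{\ov\zeta}\in L^1(0,1)$.

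Now apply Thm.~\ref{thm:ci} to $\ov\zeta$ with the tolerance
$$
\ep(t):=\min\Big\{t,\ \tfrac12\min_x\ov\rho(t,x),\ \big\|\ov\rho(t)^{-1/2}\big\|_{H^2}^{-1}\Big\}.
$$
The resulting solutions have properties (a) and (c) of Thm.~\ref{thm:comp}, and they take infinitely many values at each $t>0$. As $t\to0$, $\rho(t)\to\rho_0$ in $L^\gamma$ and $z(t)\rightharpoonup z_0$ in $L^2$. So the datum is attained in the sense of distributions, and Lemma~\ref{lemma:strong} gives (b). Finally, $\rho\ge\ov\rho/2$ and $\|z\otimes z-\ov Z\|_{H^{-2}}\le\ep$ imply
$$
\int|B\times u|\dx\le\tfrac12\int\rho^{-1/2}|z|^2\dx\le\int\ov\rho^{\,-1/2}|z|^2\dx\le\cW_{\ov\zeta}+\sqrt6 .
$$
Hence $B\times u\in L^1((0,T)\times\T^3)$ for all $T<\infty$, as required by Defn.~\ref{defn:sol}.
\end{proof}

\appendix

\section{Attainment of the data and initial vacuum}\label{app}

We consider case (ii) with any $\gamma>1$. The following lemma is standard.

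\begin{lemma}\label{lemma:strong}
Let $(\rho,u,B)(t)$, $t>0$, be finite-energy states with $\cE(t)\le\cE_0$. Suppose that $(\rho,\rho u,B)(t)\to(\rho_0,\rho_0u_0,B_0)$ in the sense of distributions as $t\to0$. Then $(\rho,\sqrt\rho\,u,B)(t)\to(\rho_0,\sqrt{\rho_0}\,u_0,B_0)$ in $L^\gamma\times L^2\times L^2$.
\end{lemma}

\begin{proof}
The kinetic, internal and magnetic energies are each convex and weakly lower semicontinuous in $(\rho,\rho u,B)$. Their sum is at most $\cE_0$, so each of them converges to its initial value. By uniform convexity, $\rho$ and $B$ converge strongly.

Any weak $L^2$ limit point $a$ of $\sqrt\rho\,u$ then satisfies $\sqrt{\rho_0}\,a=\rho_0u_0$ and $\|a\|_{L^2}\le\|\sqrt{\rho_0}\,u_0\|_{L^2}$. Hence $a=\sqrt{\rho_0}\,u_0$. Since the norms converge, the convergence is strong.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:nonex}]
Suppose that there is an admissible weak solution. By Lemma~\ref{lemma:strong}, as $t\to0$ we have $B(t)\to B_0$ in $L^2$ and $\int_O(\rho|u|^2+\rho^\gamma)\dx\to0$. Choose $\varphi\in\Cc(O;\R^3)$ with $\int\sM(B_0):\nabla\varphi\dx=1$. The momentum equation gives
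$$
\int\rho u(t)\cdot\varphi\dx=t+o(t).
$$
On the other hand, let $y(t):=(\int\rho(t)|\varphi|^2\dx)^{1/2}$. Then $y(0)=0$, and the continuity equation gives $|(y^2)'|\le Ky$ for some constant $K$. So $y(t)\le Kt$, and
$$
\Big|\int\rho u(t)\cdot\varphi\dx\Big|\le y(t)\Big(\int_O\rho|u|^2\dx\Big)^{1/2}=o(t).
$$
This is a contradiction.
\end{proof}

\end{document}
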